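# The critical value of the one-dimensional long-range contact process: a proof of the Durrett–Perkins conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the contact process on $\mathbb Z$ with range $M$ has critical value $1+\theta_cM^{-2/3}+O(M^{-2/3-1/60})$, where $\theta_c$ is the critical parameter of the KPP equation with branching noise. This settles a 1999 conjecture of Durrett and Perkins. The result extends to a general class of kernels, and we also identify the scaling limit of the survival probability. The proof turns the self-duality of logistic branching into two generator inequalities, which compare the particle system with the equation uniformly in time.

## 1. Introduction

Let $p$ be a symmetric probability distribution on $\mathbb Z\setminus\{0\}$. In the contact process each particle dies at rate $1$, and a particle at $x$ sends an offspring to $x+j$ at rate $\lambda p(j)$. Births onto occupied sites are suppressed. Let $\Pi(\lambda)$ be the survival probability from one particle, and let $\lambda_c=\inf\{\lambda:\Pi(\lambda)>0\}$. Write $\lambda_c(M)$ when $p$ is uniform on $\{1\le |j|\le M\}$.

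### Previous results

Bramson, Durrett and Swindle [BDS] proved that
$$cM^{-2/3}\le\lambda_c(M)-1\le CM^{-2/3}.$$
Mueller and Tribe [MT2] proved that, on bounded rescaled time intervals, the density of the process with $\lambda=1+\theta M^{-2/3}$ converges to the solution of
$$\partial_tU=\tfrac16U''+\theta U-U^2+\sqrt{2U}\,\dot B,\tag{1}$$
where $\dot B$ is space-time white noise. They also proved [MT1] that (1) has a critical value $\theta_c\in(0,\infty)$ for survival.

Durrett and Perkins [DP] found the sharp asymptotics of $\lambda_c(M)$ in all dimensions $d\ge2$. For $d=1$ they conjectured, after their Theorem 2, that
$$\lambda_c(M)-1\sim\theta_cM^{-2/3}.$$
Lalley, Perkins and Zheng [LPZ, §1.5] call this link "long-conjectured (but still unresolved)", and Frei and Perkins [FP, §1.2] also record it as open. I know of no later improvement on [BDS] in dimension one. The difficulty is to interchange the limits $M\to\infty$ and $t\to\infty$.

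### New results

Fix $C_0\ge1$. We allow any symmetric kernel with
$$C_0/M\ge p(1)\ge p(2)\ge\cdots,\qquad p(j)=0\ \text{ for }|j|>M.$$
Put
$$D=\tfrac12\sum_j j^2p(j),\qquad N=(6D)^{1/3},\qquad \varepsilon=M^{-1/60}.$$

**Theorem 1.** *Uniformly over these kernels, $N(\lambda_c-1)=\theta_c+O(\varepsilon)$ as $M\to\infty$. In particular,*
$$\lambda_c(M)=1+\theta_cM^{-2/3}+O(M^{-2/3-1/60}).$$

Let $\varrho(\theta)$ be the mean density of the upper invariant law of (1). It vanishes for $\theta<\theta_c$ and is positive for $\theta>\theta_c$.

**Theorem 2.** *For each compact interval $J\subset(0,\infty)$ there are $C$ and $M_0$, depending only on $J$ and $C_0$, such that for all $M\ge M_0$ and $\theta\in J$,*
$$(1-C\varepsilon)\,\varrho(\theta-C\varepsilon)\ \le\ N\,\Pi(1+\theta/N)\ \le\ (1+C\varepsilon)\,\varrho(\theta+C\varepsilon).$$

Thus $N\Pi(1+\theta/N)\to\varrho(\theta)$ at every continuity point of $\varrho$. Theorem 1 follows by taking $J=[\theta_c/2,2\theta_c]$ and $\theta=\theta_c\pm2C\varepsilon$, and noting that $6D=(M+1)(2M+1)/2$ for the uniform kernel. The exponent $1/60$ is not optimized.

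### Method

The idea comes from Hutzenthaler and Wakolbinger [HW]. They compare a logistic branching system with its mean-field model for all times, by interpolating between the two evolutions and showing that the difference of the generators has a sign. They also use a self-duality in which the competition of one process cancels the branching noise of the other. For (1), this self-duality is in Horridge and Tribe [HT].

We combine the two arguments, with the stochastic PDE in place of the mean-field model. For each direction we build an exponential function $H(\xi,u)$ on which the difference of the two generators has a sign at *every* pair of states. No error accumulates in time, so no block construction is needed.

Approximate duality on bounded time intervals was used by Mytnik [M]. The quadratic correction in §4.1 is an instance of the perturbed test function method. The random translation in §3.2 is related to the use of Hölder's inequality in [HW, §8] and to an argument of Junk [J] for polymers.

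## 2. Preliminaries

Throughout, $\theta\in J$, $\lambda=1+\theta/N$, and $M$ is large. Constants $C$ depend only on $C_0$ and $J$. In Lemmas 5, 7 and 9 and the proofs of Propositions 6 and 10, they do not depend on the large constant $\kappa$, which is chosen after them and before $M_0$. We have
$$M=\varepsilon^{-60},\qquad D\asymp M^2,\qquad 1/N\asymp\varepsilon^{40}.$$

Write $\langle f,g\rangle=\int_{\mathbb R}fg$ and $Pf(x)=\sum_jp(j)f(x+j)$. We smooth with the probability densities $k_s(x)=(\pi s)^{-1}\operatorname{sech}(x/s)$. They satisfy
$$k_s\le 1/s,\qquad |k_s'|\le k_s/s,\qquad k_s(x+y)\le e^{|y|/s}k_s(x),\qquad |k_s^{(i)}|\le Cs^{-i}k_s\quad(i\le6).\tag{2}$$

### The contact process

For $\xi\in\{0,1\}^{\mathbb Z}$ put $r=P\xi$. The generator is
$$\mathcal L\Phi(\xi)=\sum_yq_y\big(\Phi(\xi^y)-\Phi(\xi)\big),\qquad q_y=\lambda r(y)(1-\xi(y))+\xi(y),$$
where $\xi^y$ is $\xi$ flipped at $y$. Continuous functions with $\sum_y\sup_\xi|\Phi(\xi^y)-\Phi(\xi)|<\infty$ are in its domain. The upper invariant law is translation invariant and has density $\Pi(\lambda)$. See [L].

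### The stochastic PDE

We use the following known facts for $\theta>0$.

* Equation (1) has a solution, unique in law, with continuous paths in the space $C^+_{\rm tem}$ of nonnegative continuous functions of subexponential growth [T, Theorem 2.2]. If $U_0$ has compact support, domination by super-Brownian motion gives compact support on bounded time intervals and $E\int U_t\le e^{\theta t}\int U_0$.
* From any nonzero $U_0\in C_c^+$, the solution dies out almost surely if $\theta<\theta_c$ and survives with positive probability if $\theta>\theta_c$ [MT1, Theorem 1].
* The upper invariant law $\nu$ is stationary and translation invariant, and
$$P_{U_0}(U\text{ dies out})=\int e^{-\langle f,U_0\rangle}\,\nu(df),\qquad U_0\in C_c^+.\tag{3}$$
See [HT] and [K, Proposition 2.4 and Remark 2.5]. Theorem 1 needs this only for $\theta\ne\theta_c$.

For any deterministic $U_0$, Jensen's inequality shows that $y(t)=E\langle U_t,k_1\rangle$ satisfies $y'\le Cy-y^2$. So $y(1)$ is bounded independently of $U_0$, and $\varrho(\theta)<\infty$. Stationarity then gives $E_\nu U(0)^2=\theta\varrho(\theta)$.

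We compare the contact process with
$$\partial_tu=\hat Du''+au-bu^2+\sqrt{2bu}\,\dot B.\tag{4}$$
Put $\tau=(6\hat D)^{1/3}b^{-4/3}$. Then $u(t,x)=(b\tau)^{-1}U(t/\tau,x/(b\tau)^2)$ solves (4) when $U$ solves (1) with parameter $a\tau$. This scaling preserves (3). The upper invariant law of (4) satisfies
$$m:=Eu(0)=\frac{\varrho(a\tau)}{b\tau},\qquad Eu(0)^2=\frac ab\,m.\tag{5}$$
We write $\mathcal G\Phi$ for the drift of a functional, so that $\Phi(u_t)-\int_0^t\mathcal G\Phi(u_s)\,ds$ is a local martingale.

### Two lemmas

The first is a one-sided form of the standard duality argument [EK, §4.4].

**Lemma 3.** *Let $(\xi_t)$ and $(u_t)$ be independent, let $H$ be bounded, and let $E|R(\xi_s,u_t)|$ be locally bounded. Suppose that $H(\xi_t,u)-\int_0^tR(\xi_s,u)\,ds$ is a martingale for each $u$. If $H(\xi,u_t)-\int_0^tR(\xi,u_s)\,ds$ is a submartingale for each $\xi$, then*
$$\int_0^TEH(\xi_t,u_0)\,dt\le\int_0^TEH(\xi_0,u_t)\,dt.$$
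*If it is a supermartingale, the reverse inequality holds.*

*Proof.* Put $h(s,t)=EH(\xi_s,u_t)$. In the first case,
$$\int_0^T[h(T-t,t)-h(0,t)]\,dt=\iint_{s+t\le T}ER(\xi_s,u_t)\,ds\,dt\le\int_0^T[h(s,T-s)-h(s,0)]\,ds.$$
Cancel the common term. The second case is the same. ∎

For a bounded function $g$ that is constant on each $[i,i+1)$, $i\in\mathbb Z$, put $\mathcal Eg(x)=\sum_jp(j)(g(x+j)-g(x))^2$.

**Lemma 4.** *Let $L\ge M$. Then, pointwise,*

*(a) $k_L*(g(\cdot+i)-g)^2\le C\,k_L*\mathcal Eg$ for all integers $|i|\le2M$;*

*(b) $k_L*g^2-(k_L*g)^2\le C(L/M)^2\,k_L*\mathcal Eg$.*

*Proof.* Let $M'=\lfloor M/(4C_0)\rfloor$. At least half the mass of $p$ lies on $|j|>M'$. By monotonicity, $p(j)\ge1/(4M)$ for $1\le|j|\le M'$. For $|i|\le M'/2$, pass through $x+j$ and average over $|j|\le M'/2$ to get
$$(g(x+i)-g(x))^2\le C\big(\mathcal Eg(x)+\mathcal Eg(x+i)\big).$$
Any $|i|\le2M$ is a sum of boundedly many such steps, so (a) follows from (2).

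For (b), put $\bar g(x)=M^{-1}\int_0^Mg(x+y)\,dy$. Then
$$(g-\bar g)^2\le \frac1M\sum_{i=1}^M(g(\cdot+i)-g)^2,\qquad \bar g'=\frac{g(\cdot+M)-g}{M}.$$
The one-sided and two-sided exponential laws of scale $L$ satisfy the Poincaré inequality $\operatorname{Var}f\le4L^2E(f')^2$. The density $k_L$ is comparable to the two-sided one, so it satisfies this inequality with constant $CL^2$. Apply it to $\bar g$ and use (a). ∎

## 3. The lower bound in Theorem 2

In this section $\xi$ is finite, and
$$n=\lfloor\varepsilon M\rfloor,\qquad \ell=M\varepsilon^{-4},\qquad L=M\varepsilon^{-8},\qquad V=\varepsilon^{18},\qquad c=\frac1{nV}\asymp\frac\varepsilon N.$$

### 3.1 A supersolution built from the particles

For $x\in\mathbb R$ define
$$\rho(x)=\frac1n\sum_{x<y\le x+n}\xi(y),\qquad \omega=e^{-\rho/V},\qquad F=V(1-\omega),\qquad W=k_L*F.$$
Then $0\le W\le V$, and $W$ inherits the last three bounds of (2) with $s=L$.

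Put $\lambda_1=\lambda(1-e^{-c})/c$ and $\lambda_2=(e^c-1)/c$. Then $\lambda_1-\lambda_2=(\theta+O(\varepsilon))/N>0$. Define $\mu,h>0$ by
$$\mu h^2=\varepsilon D,\qquad \mu h^4=\tfrac12\lambda_1\sum_jj^4p(j),$$
so that $h^2\asymp M^2/\varepsilon$. Set
$$\mathcal Sf=\mu\big(f(\cdot+h)+f(\cdot-h)-2f\big),\qquad \hat D=(\lambda_1-\varepsilon)D,\qquad \mathcal Af=\hat Df''+\mathcal Sf.$$

**Lemma 5.** *For every finite $\xi$, pointwise on $\mathbb R$,*
$$\mathcal LW\ge\mathcal AW+\frac{\theta-C\varepsilon}NW-(1+C\varepsilon)W^2.$$

*Proof.* **Step 1: the exact drift.** Let $Q(x)=n^{-1}\sum_{x<y\le x+n}\xi(y)r(y)$. Births in $(x,x+n]$ occur at rate $\lambda n(P\rho-Q)$, and deaths at rate $n\rho$. Hence $\mathcal LF=\lambda_1\omega(P\rho-Q)-\lambda_2\omega\rho$.

Put $\gamma(\eta)=\eta-1+e^{-\eta}$, $\eta_j=(\rho(x+j)-\rho(x))/V$, and
$$\Gamma=\omega(P\rho-\rho)-(PF-F)=V\omega\sum_jp(j)\gamma(\eta_j).$$
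Then
$$\mathcal LF=\lambda_1(PF-F)+\lambda_1(\Gamma-\omega Q)+(\lambda_1-\lambda_2)\omega\rho.\tag{6}$$
Since $\gamma(\eta)-(1-e^{-\eta/2})^2=2\gamma(\eta/2)\ge0$, we have
$$\Gamma\ge V\,\mathcal E\sqrt\omega\ge \mathcal EF/(4V).\tag{7}$$

**Step 2: the suppressed births.** Let $\tilde p(j)=\max_{|i-j|\le n}p(i)$. This function dominates $p$ and is supported in $[-2M,2M]$. Its total mass is $1+(2n+1)p(1)\le1+C\varepsilon$. For $y\in(x,x+n]$,
$$r(y)=\sum_j\frac1n\sum_{x+j<y'\le x+j+n}p(y'-y)\xi(y')\le\sum_j\tilde p(j)\rho(x+j).$$
With $s=\rho(x)/V$, this gives
$$\omega Q\le V^2\omega\sum_j\tilde p(j)(s^2+s\eta_j).\tag{8}$$

Suppose that $s\le\varepsilon^{-1/2}$. For every $\eta\le1/V$ we have both
$$s\eta\le\varepsilon s^2+C\varepsilon^{-1}\gamma(\eta)\qquad\text{and}\qquad s\eta\le\varepsilon s^2+C\varepsilon^{-1/2}V^{-1}(1-e^{-\eta/2})^2.$$
These are trivial for $\eta\le0$. For $0<\eta\le1$, use $s\eta\le\varepsilon s^2+\eta^2/\varepsilon$. For $\eta>1$, use $\eta\le C\gamma(\eta)$ and $\eta\le1/V$ respectively.

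In (8), apply the first bound to the weight $p$ and the second to the weight $\tilde p-p$. Also $V^2\omega s^2\le F^2$, because $s\le2\sinh(s/2)$. Therefore
$$\omega Q\le(1+C\varepsilon)F^2+\frac{CV}\varepsilon\Gamma+C\varepsilon^{-1/2}V\sum_j(\tilde p-p)(j)\Big(\sqrt{\omega(x+j)}-\sqrt{\omega(x)}\Big)^2.$$
This also holds when $s>\varepsilon^{-1/2}$, since then $\omega Q\le\exp(-\varepsilon^{-1/2})\le V^2/4\le F^2$.

Convolve with $k_L$. By Lemma 4(a), (7), and $\sum(\tilde p-p)\le C\varepsilon$,
$$k_L*(\omega Q)\le(1+C\varepsilon)\,k_L*F^2+C\varepsilon^{1/2}\,k_L*\Gamma.\tag{9}$$

**Step 3: smoothing.** By Lemma 4(b) and (7),
$$k_L*F^2\le W^2+C(L/M)^2V\,k_L*\Gamma=W^2+C\varepsilon^2\,k_L*\Gamma.$$
Moreover $\omega\rho\ge\omega F=F-F^2/V$, and $(\lambda_1-\lambda_2)/V\le\varepsilon$. Convolve (6) with $k_L$ and insert these bounds and (9). The resulting coefficient of $k_L*\Gamma$ is positive, so
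$$\mathcal LW\ge\lambda_1(PW-W)+\frac{\theta-C\varepsilon}NW-(1+C\varepsilon)W^2.$$

By the choice of $\mu$, $h$ and $\hat D$, the Taylor expansions of $\lambda_1(PW-W)$ and $\mathcal AW$ agree through order five. Their difference is therefore at most $C(M^6+\mu h^6)L^{-6}W\le C\varepsilon^{47}W\le\varepsilon W/N$ in absolute value. ∎

### 3.2 The generator inequality

Take a solution of (4) with the above $\hat D$. Translate it by an independent random walk that makes each of the jumps $\pm h$ at rate $\mu$. In this section $u_t$ is the translated process, and $\mathcal G$ includes these jumps. The upper invariant law is still stationary, because it is translation invariant.

Define
$$f=k_\ell*u,\qquad g=\log(1+f),\qquad \phi=\frac f{1+f},\qquad H(\xi,u)=e^{-\langle W,g\rangle}.$$
Note that $\phi\le g\le f$ and $f-\phi=f\phi$.

**Proposition 6.** *Let $\kappa$ be a large constant, $b=1+\kappa\varepsilon$, and $0<a\le(\theta-\kappa\varepsilon)/N$. Then $\mathcal LH\le\mathcal GH$ for all finite $\xi$ and all $u\in C^+_{\rm tem}$.*

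*Proof.* **The particle side.** A birth or death changes $W$ by $\pm\delta$, where $\delta\ge0$ and $\int\delta\le1$. By Jensen's inequality,
$$e^{-\langle\delta,g\rangle}-1\le-\langle\delta,\phi\rangle,\qquad e^{\langle\delta,g\rangle}-1\le\langle\delta,f\rangle=\langle\delta,\phi\rangle+\langle\delta,f\phi\rangle.$$
The sum of $\delta$ over all possible deaths is at most $W$, because $F$ is a concave function of $\rho$ that vanishes at $0$. Hence
$$\mathcal LH/H\le-\langle\mathcal LW,\phi\rangle+\langle W,f\phi\rangle.$$
We have $|\mathcal AW|\le C(M/L)^2W\le\varepsilon W$ and $0\le g-\phi\le f\phi$. So Lemma 5 gives
$$\frac{\mathcal LH}H\le-\langle\mathcal AW,g\rangle-\frac{\theta-C\varepsilon}N\langle W,\phi\rangle+(1+C\varepsilon)\big(\langle W^2,\phi\rangle+\langle W,f\phi\rangle\big).\tag{10}$$

**The continuum side.** Since $e^{-x}-1\ge-x$, the translations contribute at least $-\langle W,\mathcal Sg\rangle=-\langle\mathcal SW,g\rangle$ to $\mathcal GH/H$.

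Between translations we apply Itô's formula. All integrals converge, since $k_\ell$ and $W$ decay exponentially. The Itô correction for $\log(1+f)$ is nonpositive, so the drift of $g$ is at most
$$\frac{\hat Df''+af-b\,k_\ell*u^2}{1+f}\le\hat Dg''+a\phi-(b-\varepsilon)f\phi.$$
Here we used $k_\ell*u^2\ge f^2$, $f''/(1+f)=g''+(g')^2$, and $\hat D(g')^2\le\hat D\phi^2/\ell^2\le\varepsilon f\phi$.

The quadratic variation of $\langle W,g\rangle$ grows at rate $2b\langle u,\zeta^2\rangle$, where $\zeta=k_\ell*(W(1-\phi))$. By (2), $k_\ell*W^i=(1+O(\ell/L))W^i$ for $i=1,2$. Using $\zeta^2\ge2\zeta W-W^2$ and $W\le V$,
$$\begin{aligned}\langle u,\zeta^2\rangle&\ge(1-C\ell/L)\langle u,W^2\rangle-2V\langle u,k_\ell*(W\phi)\rangle\\&\ge(1-\varepsilon)\langle W^2,f\rangle-2V\langle W,f\phi\rangle.\end{aligned}$$
Altogether,
$$\frac{\mathcal GH}H\ge-\langle\mathcal AW,g\rangle-a\langle W,\phi\rangle+(b-C\varepsilon)\big(\langle W^2,\phi\rangle+\langle W,f\phi\rangle\big).$$
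For large $\kappa$ this dominates the right side of (10). ∎

### 3.3 Conclusion of the lower bound

Start $\xi$ from one particle and $u$ from its upper invariant law. The function $R=\mathcal LH$ satisfies $|R|\le3|\xi|$. So the local submartingale given by Proposition 6 is a true submartingale, and Lemma 3 applies. Since $H(\emptyset,u)=1$, dividing by $T$ and letting $T\to\infty$ gives
$$\Pi(\lambda)\ge E\big[1-e^{-\langle W_0,g\rangle}\big],$$
where $W_0$ is the field of one particle.

We have $\int W_0=(1-e^{-c})/c\in[1-c,1]$. Use $1-e^{-x}\ge x-x^2/2$, $f-f^2/2\le g\le f$, Jensen's inequality and (5):
$$\Pi(\lambda)\ge(1-c)Eu(0)-Eu(0)^2\ge(1-\varepsilon)\frac{\varrho(a\tau)}{b\tau}.$$
Here $\tau=(1+O(\varepsilon))N$. For any large enough constant $C_1$ we may take $a=(\theta-C_1\varepsilon)/\tau$. This proves the lower bound in Theorem 2.

## 4. The upper bound in Theorem 2

Now $\xi$ is arbitrary and $u\in C_c^+$. The notation introduced in §3 is no longer in force. Put
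$$\ell=M\varepsilon^{-12},\qquad L=M\varepsilon^{-15},\qquad V=\varepsilon^{32},\qquad K=4\varepsilon^{-2},\qquad \beta=1-\varepsilon.$$

### 4.1 A subsolution built from the particles

For a function $f$ on $\mathbb Z$ write $[f](z)=\sum_yk_\ell(z-y)f(y)$, for $z\in\mathbb R$. Define
$$\rho=\big[\xi(1-\beta r/2)\big],\qquad Q=\big[r\xi+r^2(1-\xi)\big],\qquad S=\big[\varepsilon r\xi+\beta r^2(1-\xi)\big].$$
By (2), $[1]=1+O(1/\ell)$ and $[r]=(1+O(M^2/\ell^2))[\xi]$. Consequently $0\le\rho\le2$, and
$$\rho\le[\xi]\le\min(2\rho,\rho+Q),\qquad \rho^2\le C[r^2]\le CQ,\qquad S\ge\varepsilon Q,\qquad |\rho'|\le\rho/\ell.\tag{11}$$

On $[0,2]$ let $\chi(x)=x/G(x)$, where $G(x)=1+Kx(3-x)$. Then
$$\chi'=\frac{1+Kx^2}{G^2}=\chi^2\,(x^{-2}+K),\qquad \chi''=\frac{2Kx}{G^2}-\frac{2K(3-2x)\chi'}{G}.$$
Since $1+Kx^2\le G^2\le(1+3Kx)^2\le(1+9K)(1+Kx^2)$, we get
$$\frac1{10K}\le\chi'\le1=\chi'(0),\qquad |\chi''|\le10K,\qquad x-3Kx^2\le\chi\le x.\tag{12}$$
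Set $Y=\chi(\rho)$.

**Lemma 7.** *For every $\xi$, pointwise on $\mathbb R$,*
$$\mathcal L\rho\le D\rho''+\frac{\theta+C\varepsilon}N\rho-S+C\varepsilon^{12}Q,\tag{13}$$
$$\mathcal LY\le DY''+\frac{\theta+C\varepsilon}NY-(1-C\varepsilon)Y^2-\varepsilon^5Q.\tag{14}$$

*Proof.* Occupying the site $y$ increases $\rho(z)$ by
$$\begin{aligned}\Delta_y&=k_\ell(z-y)-\frac\beta2\sum_xp(x-y)\xi(x)\big(k_\ell(z-y)+k_\ell(z-x)\big)\\&=k_\ell(z-y)\big(1-\beta r(y)+O(\varepsilon^{12})r(y)\big).\end{aligned}$$
In particular,
$$k_\ell(z-y)(1-r(y))\le\Delta_y\le k_\ell(z-y).\tag{15}$$

We have $\mathcal L\rho=\sum_y(\lambda r(1-\xi)-\xi)(y)\,\Delta_y$. The identity
$$(r(1-\xi)-\xi)(1-\beta r)=r-\xi-\varepsilon r\xi-\beta r^2(1-\xi)$$
therefore gives
$$\mathcal L\rho\le[r]-[\xi]+(\theta/N)[r]-S+C\varepsilon^{12}Q.$$
By Taylor's formula and (2),
$$[r]-[\xi]=D[\xi]''+O(M^4/\ell^4)[\xi]=D\rho''+O(\varepsilon^{24})Q+O(\varepsilon^{48})\rho.$$
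Together with $[r]\le(1+\varepsilon)(\rho+Q)$, this proves (13).

For $0\le t\le\varepsilon/2$ we have $\varepsilon r\xi+\beta r^2(1-\xi)\ge\beta(2tr-t^2)$, as one checks separately for $\xi=0$ and $\xi=1$. Taking $t=\min(\rho(z),\varepsilon/2)$ gives $S(z)\ge(1-C\varepsilon)t^2$. For $\rho>0$,
$$\chi'(\rho)t^2=Y^2(t^2/\rho^2+Kt^2)\ge Y^2.$$
Use this on $(1-\varepsilon)S$, and use (11) and (12) on $\varepsilon S$:
$$\chi'(\rho)S\ge(1-C\varepsilon)Y^2+\varepsilon^4Q/40.\tag{16}$$

By (11), (12) and (15),
$$\mathcal LY\le\chi'(\rho)\mathcal L\rho+5K\sum_yq_y\Delta_y^2\le\chi'(\rho)\mathcal L\rho+CK\rho/\ell,$$
$$D\chi'(\rho)\rho''\le DY''+CK\varepsilon^{24}Q,\qquad \rho\le Y+CKQ.$$
Since $K/\ell\le\varepsilon/N$, combining these with (13) and (16) gives (14). The errors proportional to $Q$ total at most $C\varepsilon^{12}Q$, and are absorbed by the last term of (16). ∎

**Lemma 8.** *Let $W$ be an integrable $C^1$ function, not depending on $\xi$, with $0\le W\le V$ and $|W'|\le W/L$. Then $H=e^{-\langle Y,W\rangle}$ satisfies $|\mathcal LH|\le C\int W$ and*
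$$\frac{\mathcal LH}H\ge-D\langle Y'',W\rangle-\frac{\theta+C\varepsilon}N\langle Y,W\rangle+(1-C\varepsilon)\big(\langle Y^2,W\rangle+\langle Y,W^2\rangle\big).$$

*Proof.* A flip at $y$ changes $\langle Y,W\rangle$ by $\pm s_y$, where $0\le s_y\le(k_\ell*W)(y)\le V$. This gives the first claim. It also gives
$$\frac{\mathcal LH}H\ge-\langle\mathcal LY,W\rangle+\frac{1-\varepsilon}2\sum_yq_ys_y^2.\tag{17}$$

By (12) and (15), the flip changes $Y(z)$ in absolute value by at least
$$k_\ell(z-y)\big(1-\varepsilon-r(y)-10K\rho(z)\big).$$
Use $s_y^2\ge2s_yW(y)-W(y)^2$ and $k_\ell*W^i=(1+O(\varepsilon^3))W^i$ for $i=1,2$. We obtain
$$s_y^2\ge(1-C\varepsilon)(k_\ell*W^2)(y)-2V\int k_\ell(z-y)\big(r(y)+10K\rho(z)\big)W(z)\,dz.$$
By (11),
$$[q]\ge(2-\varepsilon)Y-Q,\qquad [qr]\le2Q,\qquad \rho\,[q]\le CQ.$$
Hence
$$\tfrac12\sum_yq_ys_y^2\ge(1-C\varepsilon)\langle Y,W^2\rangle-CKV\langle Q,W\rangle.$$
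Insert this and (14) into (17), and use $CKV\le\varepsilon^5$. ∎

### 4.2 A supersolution built from the stochastic PDE

Let $u$ solve (4) with
$$\hat D=D,\qquad b=1-\kappa\varepsilon,\qquad (\theta+\kappa\varepsilon)/N\le a\le2\theta/N.$$
Put $c=(b+\varepsilon)L/D\asymp\varepsilon^{45}$ and $h=Lc\asymp\varepsilon^{-30}$.

Given $z$, let $z-z_-$ and $z_+-z$ be independent exponential variables of mean $L$. Write $\mathbf E$ for expectation over these two variables only. Define
$$X_-=c\int_{z_-}^zu,\qquad X_+=c\int_z^{z_+}u,\qquad X=X_-+X_+,\qquad R_\pm=\mathbf Ee^{-X_\pm},$$
$$v(z)=\frac{\mathbf E(1-e^{-X})}{2h}=\frac{1-R_-R_+}{2h},\qquad v_\pm=\frac{1-R_\pm}h=\mathbf E\big[e^{-X_\pm}u(z_\pm)\big].$$
The last equality is an integration by parts. Differentiating in $z$ gives
$$R_\pm'=\pm\big((cu+L^{-1})R_\pm-L^{-1}\big),\qquad v'=\frac{R_--R_+}{2hL}.\tag{18}$$
So $v$ is $C^2$, and $|v'|\le v/L$ because $|R_--R_+|\le1-R_-R_+$.

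The derivative of $v(z)$ with respect to $u(y)$ is
$$w_z(y)=\frac1{2L}\mathbf E\big[e^{-X};\,z_-\le y\le z_+\big]\le\frac{e^{-|y-z|/L}}{2L}.$$
It satisfies
$$\int w_z(y)\,dz\le1,\qquad \langle w_z,u\rangle=\frac{\mathbf E[Xe^{-X}]}{2h}\le v(z).\tag{19}$$

Finally let $\psi(x)=V(1-\sigma^3)$, where $\sigma=(1-x/(3V))_+$. This function is concave and $C^2$, with $\psi'=\sigma^2$ and $x\sigma\le\psi\le x$. Therefore
$$\psi-\psi^2/V\le x\psi'\le\psi,\qquad x^2\psi'\le\psi^2,\qquad x|\psi''|\le\psi/V.\tag{20}$$
Set $W=\psi(v)$. It satisfies the hypotheses of Lemma 8, and $\int W\le\int v\le\int u$.

**Lemma 9.** *Pointwise on $\mathbb R$,*
$$\mathcal GW\ge DW''+(a-\varepsilon/N)W-(b+2\varepsilon)W^2.$$
*For bounded $Y\ge0$, the quadratic variation of $\langle Y,W\rangle$ grows at rate at most $2b\langle Y^2,W\rangle$.*

*Proof.* **Step 1: the exact drift.** For smooth $u$, moving $z,z_-,z_+$ together gives
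$$\partial_z^2(1-e^{-X})=ce^{-X}\big(u'(z_+)-u'(z_-)\big)-c^2e^{-X}\big(u(z_+)-u(z_-)\big)^2.$$
Use this to rewrite the heat term in Itô's formula. The result is
$$\mathcal Gv=Dv''+\frac{Dc}{2L}\mathbf E\big[e^{-X}(u(z_+)-u(z_-))^2\big]+(a-bc)\langle w_z,u\rangle-b\langle w_z,u^2\rangle,\tag{21}$$
and the martingale part of $v(z)$ is $\iint w_z(y)\sqrt{2bu(y)}\,B(dy,dt)$.

To justify this for the actual solution, perform the calculation for a spatial mollification of $u$. After the substitution no derivative of $u$ remains, since (18) expresses $v''$ through $u$ and $R_\pm$. The solution is jointly continuous and has compact support on bounded time intervals. So every term converges as the mollification is removed.

**Step 2: three estimates.** Put $Z=\mathbf E[e^{-X}(u(z_-)^2+u(z_+)^2)]$. By independence, the second term of (21) equals $(b+\varepsilon)(Z/2-v_-v_+)$.

For $y>z$ we have
$$w_z(y)\le \frac{R_-}{2L}\exp\Big(-\frac{y-z}L-c\int_z^yu\Big),$$
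and symmetrically for $y<z$. Integrating against $u^2$ gives the first estimate,
$$\langle w_z,u^2\rangle\le Z/2.$$

Next, $1-e^{-X}-Xe^{-X}\le(1-e^{-X})^2$. The Poincaré inequality for the two independent exponential variables gives $\operatorname{Var}(1-e^{-X})\le4h^2Z$. This yields the second estimate,
$$v-\langle w_z,u\rangle\le\frac{\mathbf E(1-e^{-X})^2}{2h}\le2h(v^2+Z).$$

Since $ah\le C\varepsilon^{10}$, inserting these two estimates in (21) leaves $Z$ with a nonnegative coefficient. Thus
$$\mathcal Gv\ge Dv''+(a-bc)v-(b+\varepsilon)v_-v_+-2ahv^2.\tag{22}$$

For the third estimate, note that $(1-R_-)(1-R_+)\le(1-\sqrt{R_-R_+})^2$ and $R_-R_+=1-2hv$. Hence
$$v_-v_+\le\frac{v^2}{1-2hv}\le(1+C\varepsilon^2)v^2\qquad\text{when }v\le3V.\tag{23}$$

**Step 3: applying $\psi$.** Itô's formula gives $\mathcal GW=\psi'(v)\mathcal Gv+b\psi''(v)\langle w_z^2,u\rangle$. We have $\psi'(v)=0$ for $v\ge3V$. Also $\psi'(v)v''\ge W''$ and $\langle w_z^2,u\rangle\le v/L$. By (20), (22) and (23),
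$$\mathcal GW\ge DW''+\Big(a-bc-\frac1{LV}\Big)W-\Big(b+\varepsilon+C\varepsilon^2+2ah+\frac aV\Big)W^2.$$
Here $bc+1/(LV)\le C\varepsilon^{43}\le\varepsilon/N$ and $a/V\le C\varepsilon^8$. This proves the drift bound.

By Cauchy–Schwarz, (19) and (20), the rate of quadratic variation is
$$2b\int u(y)\Big(\int Y(z)\psi'(v(z))w_z(y)\,dz\Big)^2dy\le2b\int Y(z)^2\psi'(v(z))\langle w_z,u\rangle\,dz\le2b\langle Y^2,W\rangle.\qquad∎$$

**Proposition 10.** *For a large constant $\kappa$, the function $H(\xi,u)=e^{-\langle Y(\xi),W(u)\rangle}$ satisfies $\mathcal GH\le\mathcal LH$ for all $\xi$ and all $u\in C_c^+$.*

*Proof.* Lemma 9 gives
$$\frac{\mathcal GH}H\le-D\langle Y,W''\rangle-(a-\varepsilon/N)\langle Y,W\rangle+(b+2\varepsilon)\langle Y,W^2\rangle+b\langle Y^2,W\rangle.$$
The functions $W,W',W''$ decay exponentially, so $\langle Y,W''\rangle=\langle Y'',W\rangle$. Now compare with Lemma 8. ∎

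### 4.3 Conclusion of the upper bound

Start $\xi$ from its upper invariant law. Start $u$ from $\delta\varphi$, where $\delta>0$ and $\varphi\in C_c^+$ has integral $1$. By Lemma 8, $R=\mathcal LH$ satisfies $|R|\le C\int u$. So the local supermartingale given by Proposition 10 is a true supermartingale, and Lemma 3 applies.

Since $H(\xi,0)=1$, dividing by $T$, letting $T\to\infty$ and using (3) gives
$$E\big[1-H(\xi,\delta\varphi)\big]\le P_{\delta\varphi}(u\text{ survives})\le\delta m.$$
As $\delta\downarrow0$, $W(\delta\varphi)/\delta$ converges pointwise to the probability density $(2L)^{-1}e^{-|\cdot|/L}*\varphi$. By Fatou's lemma,
$$m\ge\inf_zEY(z).\tag{24}$$

It remains to compare $EY$ with $\Pi=\Pi(\lambda)$. Let $\bar q=E\big[(r\xi+r^2(1-\xi))(0)\big]$. Take expectations in (13) and integrate over $z\in[0,1]$. The left side vanishes by stationarity. The term $D\rho''$ vanishes because $E\rho$ is $1$-periodic. Using $S\ge\varepsilon Q$, we obtain
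$$(\varepsilon-C\varepsilon^{12})\,\bar q\le C\,\Pi/N.$$
By (11) and (12), for every $z$,
$$EY(z)\ge E[\xi](z)-CK\,EQ(z)\ge(1-C/\ell)\Pi-CK\bar q\ge(1-\varepsilon)\Pi.$$
Together with (24) and (5), this gives
$$(1-\varepsilon)\,\Pi(\lambda)\le\frac{\varrho(a\tau)}{b\tau}.$$
Again $\tau=(1+O(\varepsilon))N$, so for any large enough constant $C_1$ we may take $a=(\theta+C_1\varepsilon)/\tau$. This proves the upper bound, and completes the proofs of Theorems 2 and 1. ∎
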